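\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\db}{\overline{\partial}_b}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title{Bourgain-Brezis inequalities for H\"ormander vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a maximally subelliptic system built from arbitrary H\"ormander vector fields on a compact manifold. We prove that it satisfies the $L^1$ Gagliardo-Nirenberg inequality, and its strong Bourgain-Brezis form, if and only if its nilpotent approximations at the most degenerate points have no Dirac mass in their range. We then obtain these inequalities for $\db$, with no exceptional degree, on pseudoconvex CR manifolds of finite type with comparable Levi eigenvalues. The method also gives a corona theorem for the bounded functions in the conformally invariant Besov spaces of the unit ball.
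\end{abstract}

\maketitle

\section{Introduction}

This paper is about $L^1$ estimates for subelliptic systems, and about the dual problem of finding bounded solutions when the Sobolev embedding just fails. We determine when such estimates hold for maximally subelliptic systems built from any family of H\"ormander vector fields. There is no group structure, and the commutator relations may change from point to point, as they do on a CR manifold of finite type.

We first recall what happens on $\R^n$, $n\ge2$. The estimates of Bourgain-Brezis \cite{BB1,BB2} and Lanzani-Stein \cite{LS} for the de Rham complex led to the following characterization.

\begin{thm}[Van Schaftingen \cite{vS}]\label{thm:vS}
Let $A$ be a homogeneous constant coefficient operator of order $k$ whose symbol $A(\xi)$ is injective for $\xi\neq0$. Then
$$\|\nabla^{k-1}u\|_{L^{n/(n-1)}}\le C\|Au\|_{L^1}\quad\text{for all }u\in C_c^\infty$$
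if and only if $\bigcap_{\xi\ne0}\operatorname{range}A(\xi)=\{0\}$. In that case $L^1$ may be replaced by $L^1+(\dot W^{1,n})^*$.
\end{thm}

The last assertion is the strong form of the inequality, and rests on an approximation lemma from \cite{BB2}. Wang and Yung extended that lemma to stratified groups, and applied it on the Heisenberg group $\mathbb H^\nu$.

\begin{thm}[Wang-Yung \cite{WY}]\label{thm:WY}
Let $Q=2\nu+2$. If $w\in\dot{NL}^{1,Q}$ is a $(0,q)$-form on $\mathbb H^\nu$ with $q\ge1$, then $\db w=\db b$ for some $b\in L^\infty\cap\dot{NL}^{1,Q}$. If $u\in C_c^\infty$ is a $(0,q)$-form with $2\le q\le\nu-2$, then
$$\|u\|_{L^{Q/(Q-1)}}\le C\big(\|\db u\|_{L^1+(\dot{NL}^{1,Q})^*}+\|\db^*u\|_{L^1+(\dot{NL}^{1,Q})^*}\big).$$
\end{thm}

For $L^1$ estimates on groups see also Chanillo-Van Schaftingen \cite{CvS}, Baldi-Franchi-Pansu \cite{BFP}, and Van Schaftingen-Yung \cite{vSY}, who gave a sufficient condition for maximally subelliptic left-invariant systems. Yung \cite{Y} proved $L^1$ inequalities for $\db$ on a class of CR manifolds of finite type and dimension at least five, where the degrees $1$ and $\nu-1$ are again exceptional. Elliptic operators with variable coefficients are treated in \cite{HP,BMPR}. On $\R^n$, other critical spaces are treated in \cite{BRWY,A,DDSWY}, and general translation invariant constraints in \cite{Sto1,Sto3}. For general H\"ormander vector fields, to our knowledge, neither a characterization nor the strong form was known.

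We now fix our setting. Let $M$ be a compact connected manifold without boundary, of dimension $n\ge2$, with a smooth positive density. Let $X_1,\dots,X_{n_1}$ be smooth real vector fields whose iterated commutators span every tangent space. For $x\in M$, let $Q(x)$ be the least total length of $n$ commutators that are independent at $x$; the $X_l$ themselves have length one. Put
$$Q=\max_{x\in M}Q(x),\qquad Q'=\frac Q{Q-1},\qquad \Sigma=\{x\in M:Q(x)=Q\}.$$
We write $\nabla_b=(X_1,\dots,X_{n_1})$, and $X^\alpha$ for a product of $|\alpha|$ of the $X_l$. Hermitian vector bundles are regarded as subbundles of trivial ones, and sections are differentiated componentwise. The space $NL^{k,p}$ is the completion of the smooth sections in the norm $\sum_{|\alpha|\le k}\|X^\alpha u\|_{L^p}$.

Let $A=\sum_{|\alpha|\le k}a_\alpha(x)X^\alpha$, $k\ge1$, be an operator with smooth coefficients from sections of a bundle $E_0$ to sections of a bundle $E$. It is \emph{maximally subelliptic} if
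$$\|u\|_{NL^{k,2}}\le C(\|Au\|_{L^2}+\|u\|_{L^2})\quad\text{for all smooth }u.$$

Given $y_0\in M$, choose commutators $Y_1,\dots,Y_n$ that are independent at $y_0$, with lengths $\omega_j$ adding up to $Q(y_0)$. For $y$ near $y_0$ and $z\in\R^n$ set
\begin{equation}\label{eq:Psi}
r\cdot z=(r^{\omega_1}z_1,\dots,r^{\omega_n}z_n),\qquad \Psi_{y,r}(z)=\exp\Big(\sum_jr^{\omega_j}z_jY_j\Big)y.
\end{equation}
As $r\to0$, the fields $\Psi_{y_0,r}^*(rX_l)$ converge to homogeneous polynomial vector fields $\hat X_l$ on $\R^n$. We write $A$ in orthonormal frames of $E_0$ and $E$ near $y_0$, and define its \emph{nilpotent approximation} at $y_0$ by
$$\hat A=\sum_{|\alpha|=k}a_\alpha(y_0)\hat X^\alpha.$$
We say that $A$ is \emph{canceling at $y_0$} if the equation $\hat Au=e\,\delta_0$ has no distribution solution near $0$ for any nonzero $e\in E_{y_0}$. Our proofs work for any choice of the $Y_j$ and of the frames.

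\begin{thm}\label{thm:main}
For a maximally subelliptic operator $A$ of order $k$, the following are equivalent.
\begin{enumerate}[(a)]
\item $A$ is canceling at every point of $\Sigma$.
\item $\|u\|_{NL^{k-1,Q'}}\le C(\|Au\|_{L^1}+\|u\|_{L^1})$ for all smooth $u$.
\item $\|u\|_{NL^{k-1,Q'}}\le C(\|Au\|_{L^1+(NL^{1,Q})^*}+\|u\|_{L^1})$ for all smooth $u$.
\item For every section $w\in NL^{1,Q}$ of $E$ there is a continuous section $b\in NL^{1,Q}$ with $A^*b=A^*w$ and
\begin{equation}\label{eq:b}
\|b\|_{L^\infty}+\|b\|_{NL^{1,Q}}\le C\|w\|_{NL^{1,Q}}.
\end{equation}
\end{enumerate}
\end{thm}

No cancellation is required outside $\Sigma$, which may be a very thin set. Example~\ref{ex} is a $2\times2$ system on a three-manifold that is canceling only along one circle, and still satisfies (b)--(d). By contrast, no square system satisfies the condition in Theorem~\ref{thm:vS}.

Next let $M$ be a compact connected CR manifold of hypersurface type, of dimension $2\nu+1$, with a Hermitian metric. Let the $X_l$ span its complex tangent bundle. Suppose $M$ has finite commutator type $m$, so that $Q=2\nu+m$.

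\begin{thm}\label{thm:CR}
\begin{enumerate}[(a)]
\item For every $(0,q)$-form $w\in NL^{1,Q}$ with $q\ge1$, there is a continuous form $b$ that satisfies $\db b=\db w$ and \eqref{eq:b}.
\item Suppose that $M$ is pseudoconvex, and that either $M$ is the boundary of a bounded domain in $\C^2$, or $\nu\ge2$ and the eigenvalues of the Levi form are comparable to one another. Then (a) holds for $q=0$ too. In every degree, each $f\in L^Q$ in the $L^2$ range of $\db$ equals $\db b$ for a continuous $b$ with
$$\|b\|_{L^\infty}+\|b\|_{NL^{1,Q}}\le C\|f\|_{L^Q}.$$
Moreover, for all $0\le q\le\nu$ and all smooth $(0,q)$-forms $u$ orthogonal to $\ker\db\cap\ker\db^*$,
\begin{equation}\label{eq:GN}
\|u\|_{L^{Q'}}\le C\big(\|\db u\|_{L^1+(NL^{1,Q})^*}+\|\db^*u\|_{L^1+(NL^{1,Q})^*}\big).
\end{equation}
\end{enumerate}
\end{thm}

So the exceptional degrees of the de Rham complex have no counterpart here. The reason is that every function in $NL^{1,Q}$ is continuous modulo a CR function.

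This fact has a consequence in function theory. Let $\mathbb B$ be the unit ball of $\C^{\nu+1}$, $\nu\ge1$, with boundary $\mathbb S$, and let $Q=2\nu+2$. For $Q<p<\infty$, let $B_p$ be the space of functions on $\mathbb S$ with
$$[w]_p^p=\int_{\mathbb S}\int_{\mathbb S}\frac{|w(x)-w(y)|^p}{|1-\langle x,y\rangle|^{Q}}\,dx\,dy<\infty.$$

\begin{thm}\label{thm:corona}
Let $Q<p<\infty$. If $f_1,\dots,f_N\in H^\infty(\mathbb B)\cap B_p$ and $\inf_{\mathbb B}\sum_j|f_j|>0$, then there are $g_1,\dots,g_N\in H^\infty(\mathbb B)\cap B_p$ with $\sum_jf_jg_j=1$.
\end{thm}

For the disc see Nicolau \cite{Ni}. In the ball, Costea-Sawyer-Wick \cite{CSW} proved the corona theorem for the multiplier algebras of certain Hilbert spaces, using the complete Pick property. We make no claim about arbitrary data in $H^\infty(\mathbb B)$.

There are three difficulties in proving Theorem~\ref{thm:main}. The first is that the constructions of \cite{BB2,WY} use convolutions and dilations. We instead cut $w$ into localized pieces, and subtract from each piece elements of $\ker A^*$ that agree with it at well-chosen points. Proposition~\ref{prop:basic} shows, in any compact metric space, that the errors can be given a bounded sum. The telescoping sum in its proof is related to the dyadic energy estimate of Stolyarov \cite{Sto2}, which was used in \cite{DDSWY} to find bounded representatives on $\R^n$. The principle that Dirac masses are the only obstruction goes back to \cite{vS,Sto1}.

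The second is that $\ker A^*$ need not contain any section with small support, as CR functions show. We use slowly decaying sections, obtained by projecting bump functions onto $\ker A^*$.

The third is that near $\Sigma$ the geometry depends on the scale as well as the point. We attach a radius $\rho(y)$ to each point. Well above this radius, $M$ looks like a nilpotent approximation at a point of $\Sigma$. Below it the problem is subcritical, and no correction is needed.

Section~\ref{sec:pre} collects preliminaries. Sections~\ref{sec:basic} and~\ref{sec:LP} prove an approximation lemma, and Section~\ref{sec:Pi} relates its hypothesis to cancellation. The three theorems are proved in Sections~\ref{sec:main}--\ref{sec:corona}.

\section{Preliminaries}\label{sec:pre}

Let $d$ be the Carnot-Carath\'eodory distance, $V(x,r)$ the volume of the ball $B(x,r)$, and $\cM$ the associated maximal operator. Let $\lambda_s(x)$ be the sum of $|\det(Y_1,\dots,Y_n)(x)|$ over all $n$-tuples of commutators of total length $s$. By Nagel-Stein-Wainger \cite{NSW},
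$$V(x,r)\simeq\sum_{s\le Q}\lambda_s(x)r^s\quad\text{for }0<r\le1.$$
(The terms with $s>Q$ may be dropped, because $\sum_{s\le Q}\lambda_s$ is bounded below.) In particular the measure is doubling. Define
$$\rho(x)=\max_{0\le s<Q}\lambda_s(x)^{1/(Q-s)}.$$
This function is continuous, its zero set is $\Sigma$, and for $0<r\le1$ we have
\begin{equation}\label{eq:vol}
V(x,r)\gtrsim r^Q\Big(1+\frac{\rho(x)}r\Big),\qquad V(x,r)\simeq r^Q\quad\text{if }r\ge\rho(x).
\end{equation}

Fix $y_0\in\Sigma$ and $Y_1,\dots,Y_n$ as in \eqref{eq:Psi}, and put $\|z\|=\max_j|z_j|^{1/\omega_j}$. For $y$ near $y_0$, the map $\Psi_{y,1}$ is a diffeomorphism on a fixed neighborhood of $0$. If also $\rho(y)\le r\le1$, then $|\det(Y_1,\dots,Y_n)(y)|r^Q\simeq V(y,r)$. This is the hypothesis of the scaling theorem of \cite{NSW}; see \cite{Str1} for the form used here. It gives $c>0$ such that, for $y$ near $y_0$ and $r>0$ with $\rho(y)\le r\le c$:
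\begin{enumerate}
\item[(S1)] $B(y,cr)\subset\Psi_{y,r}(\{\|z\|<1\})\subset B(y,r/c)$;
\item[(S2)] the fields $\Psi_{y,r}^*(rX_l)$ are bounded in $C^N(\{\|z\|<c\})$ for every $N$, uniformly in $y$ and $r$.
\end{enumerate}

Call $(y_i,r_i)$ a \emph{critical sequence at $y_0$} if $y_i\to y_0$, $r_i\to0$ and $\rho(y_i)/r_i\to0$. For example, one may take $y_i=y_0$. Write $\Psi_i=\Psi_{y_i,r_i}$.

\begin{prop}\label{prop:blow}
Along every critical sequence at $y_0$, we have $\Psi_i^*(r_iX_l)\to\hat X_l$ in $C^\infty_{\rm loc}(\R^n)$.
\end{prop}

\begin{proof}
Write $\Psi_{y,1}^*X_l=\sum_jb_j(y,z)\partial_j$ with $b_j$ smooth. Then
$$\Psi_{y,r}^*(rX_l)=\sum_jr^{1-\omega_j}b_j(y,r\cdot z)\partial_j.$$
A Taylor monomial $b_{j\beta}(y)z^\beta$ of $b_j$ contributes $r^{-\kappa}b_{j\beta}(y)z^\beta\partial_j$, where $\kappa=\omega_j-1-\sum_s\omega_s\beta_s$. If $\kappa>0$, apply (S2) and let $r$ decrease to $\rho(y)$. This gives $|b_{j\beta}(y)|\lesssim\rho(y)^\kappa$, so these terms tend to zero along a critical sequence. The terms with $\kappa<0$ and the Taylor remainder of order $\omega_j$ are $O(r)$ in $C^\infty_{\rm loc}$. The terms with $\kappa=0$ converge to $b_{j\beta}(y_0)z^\beta\partial_j$, and these make up $\hat X_l$.
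\end{proof}

We record three consequences.

First, $r_i^kA$ and $r_i^kA^*$, written in the coordinates $\Psi_i$ and in the chosen frames, converge to $\hat A$ and to its adjoint $\hat A^*$ for Lebesgue measure.

Second, the fields $\Psi_i^*(r_i^{\omega_j}Y_j)$ converge to commutators of the $\hat X_l$ that are independent at $0$, hence everywhere by homogeneity. So on any compact subset of $\R^n$, bounds for all derivatives along the fields $\Psi_i^*(r_iX_l)$ give bounds for all ordinary derivatives once $i$ is large. The constants do not depend on the sequence. The same is true of the $\hat X_l$.

Third, call $\psi$ a \emph{bump at $(y,r)$} if it is supported in $B(y,Cr)$ and $|X^\alpha\psi|\le C_\alpha r^{-|\alpha|}$ for all $\alpha$. For $\phi\in C_c^\infty(\R^n;E_{y_0})$ and large $i$, let $\phi_i$ be the section of $E$ whose components in the frame are $\phi\circ\Psi_i^{-1}$. Then $\phi_i$ is a bump at $(y_i,r_i)$, uniformly in $i$.

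From the theory of maximally subelliptic operators we need the following.

\begin{thm}[Street \cite{Str2}]\label{thm:street}
Let $A$ be maximally subelliptic of order $k$, and let $\cL$ be the Friedrichs extension of $A^*A$. Then $\cL$ is hypoelliptic and has discrete spectrum. For $0<t\le1$,
\begin{equation}\label{eq:heat}
|X_x^\alpha X_y^\beta e^{-t^{2k}\cL}(x,y)|\le C_{\alpha\beta}\,t^{-|\alpha|-|\beta|}\,V(x,t)^{-1}e^{-cd(x,y)/t}.
\end{equation}
Let $G$ be the inverse of $\cL$ on $(\ker\cL)^\perp$, extended by zero. Then $X^\beta G(X^\alpha)^*$ is bounded on $L^p$ for $1<p<\infty$ and $|\alpha|+|\beta|\le2k$.
\end{thm}

These are the Gaussian bounds and the parametrix of \cite[Theorem 8.1.1]{Str2}, together with the $L^p$ boundedness of the singular integrals of order zero in that book. They are stated there for trivial bundles. The general case follows by adding to $A$ the operator $(X^\alpha)_{|\alpha|\le k}$ on a complement of $E_0$.

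\section{A basic inequality}\label{sec:basic}

In this section $(Z,d)$ is any compact metric space. Maps take values in a fixed finite-dimensional normed space.

\begin{prop}\label{prop:basic}
Let $N\ge1$ and $2\le p<\infty$. For $I$ in a finite set, suppose we are given numbers $r_I\in2^{\mathbb Z}$ and $c_I>0$, Borel sets $\Omega_I\subset B_I\subset Z$, a map $a_I$, and a convex set $\cC_I$ of continuous maps with $0\in\cC_I$. Assume that:
\begin{enumerate}[(i)]
\item for each $r$, every point lies in at most $N$ of the sets $B_I$ with $r_I=r$;
\item $a_I$ vanishes outside $B_I$, $|a_I|\le c_I$, and $a_I$ is $c_I/r_I$-Lipschitz;
\item for each $y\in B_I\setminus\Omega_I$ there is $h\in\cC_I$ with
$$|a_I(x)-h(x)|\le Nc_I\min\Big\{\frac{d(x,y)}{r_I},\frac{r_I}{d(x,y)}\Big\}\quad\text{for all }x\in Z.$$
\end{enumerate}
Then
\begin{equation}\label{eq:basic}
\inf_{h_I\in\cC_I}\ \max_{x\in Z}\sum_I|a_I(x)-h_I(x)|\le C_{N,p}\Big(\sum_Ic_I^p\Big)^{1/p}+2\sup_{y\in Z}\sum_{I:\,y\in\Omega_I}c_I.
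\end{equation}
\end{prop}

\begin{proof}
Let $\Gamma$ be the left side. The real continuous functions that majorize $\sum_I|a_I-h_I|$ for some choice of the $h_I$ form a convex set. It is disjoint from the open convex set $\{g:\max g<\Gamma\}$. Separating the two by the Hahn-Banach theorem gives a probability measure $\mu$ with
$$\Gamma\le\sum_Ic_I\tau_I,\qquad\tau_I:=c_I^{-1}\inf_{h\in\cC_I}\int|a_I-h|\,d\mu.$$
Abbreviate $d=d(x,y)$, and define
$$W(y,r)=\int\frac r{r+d}\,d\mu(x),\qquad\sigma(y,r)=W(y,2r)-W(y,r).$$
Then $0<W\le1$, and
$$\sigma(y,r)=\int\frac{rd}{(r+d)(2r+d)}\,d\mu(x)\ge\frac16\int\min\Big\{\frac dr,\frac rd\Big\}d\mu(x).$$

Fix $I$. Write $r=r_I$, $\tau=\tau_I$, $\theta=|a_I|/c_I$ and $s=\int\theta\,d\mu$. Since $0\in\cC_I$, we have $\tau\le s$. If $\int_{\Omega_I}\theta\,d\mu\ge s/2$, then $\tau\le2\mu(\Omega_I)$. The sum of $c_I\tau_I$ over such $I$ is at most the last term of \eqref{eq:basic}.

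For the remaining $I$ we have $\int_{B_I\setminus\Omega_I}\theta\,d\mu>s/2>0$. Let $y\in B_I\setminus\Omega_I$ and $\sigma=\sigma(y,r)$. By (iii), $\tau\le6N\sigma$. By (ii), $\theta(y)\le\theta(x)+\min\{1,d/r\}$. Multiplying this by $2r/(2r+d)$ and integrating in $x$ gives
$$\theta(y)W(y,2r)\le s+12\sigma.$$
Since $\tau\le\min\{s,6N\sigma\}$, it follows that
$$\tau^2\le Cs\sigma,\qquad\tau\,\theta(y)W(y,2r)\le Cs\sigma.$$
Let $\gamma=1/(p-1)\in(0,1]$. Raise these inequalities to the powers $\gamma$ and $1-\gamma$, and multiply. Using $\theta\le1$ and the concavity of $t^\gamma$, we get
$$\tau^{1+\gamma}\theta(y)\le Cs\,\sigma\,W(y,2r)^{\gamma-1}\le C\gamma^{-1}s\,\big(W(y,2r)^\gamma-W(y,r)^\gamma\big).$$
Now integrate over $y\in B_I\setminus\Omega_I$ and divide by $s/2$:
$$\tau_I^{1+\gamma}\le C\int_{B_I}\big(W(y,2r_I)^\gamma-W(y,r_I)^\gamma\big)\,d\mu(y).$$
We sum over these $I$. By (i), for each $y$ the integrands add up to at most $N$ times a telescoping series with sum at most $1$. Hence $\sum\tau_I^{1+\gamma}\le C$. As $1+\gamma$ is the exponent dual to $p$, H\"older's inequality completes the proof.
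\end{proof}

\section{Littlewood-Paley theory and an approximation lemma}\label{sec:LP}

We say that a linear space $\cK$ of smooth sections of $E$ \emph{has peaks} if there is $L\ge1$ with the following property. Whenever $r>0$, $L\rho(y)\le r\le1/L$ and $e\in E_y$, some $\Phi\in\cK$ satisfies
\begin{equation}\label{eq:peak}
\Phi(y)=e,\qquad|X^\alpha\Phi(x)|\le\frac{L\,|e|\,r^Q}{(r+d(x,y))^{Q+|\alpha|}}\quad\text{for }|\alpha|\le2.
\end{equation}

\begin{lemma}\label{lem:approx}
Suppose $\cK$ has peaks. Then for every section $w\in NL^{1,Q}$ of $E$ there is a continuous $b$ satisfying \eqref{eq:b}, such that $w-b$ lies in the closure of $\cK$ in $NL^{1,Q}$.
\end{lemma}

\begin{proof}
Write $\|w\|=\|w\|_{NL^{1,Q}}$. It suffices to find, for smooth $w\neq0$, some $h\in\cK$ with $\|w-h\|_{L^\infty}+\|h\|\lesssim\|w\|$. Indeed, a general $w$ is a sum of smooth sections $w^{(l)}$ with $\sum\|w^{(l)}\|\le2\|w\|$, and we can then take $b=\sum(w^{(l)}-h^{(l)})$.

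Let $\Delta=1+\sum X_l^*X_l$, acting componentwise, and let $P_t=t^2\Delta e^{-t^2\Delta}$. The kernel of $e^{-t^2\Delta}$ satisfies \eqref{eq:heat}, and decays exponentially for $t\ge1$. So the operators $X_l\Delta^{-1/2}$, which are bounded on $L^2$, are Calder\'on-Zygmund operators, and $\|w\|\simeq\|\Delta^{1/2}w\|_{L^Q}$. The Littlewood-Paley inequality for semigroups \cite{Ste} gives
\begin{equation}\label{eq:LP}
\|w\|\simeq\Big\|\Big(\int_0^\infty|t^{-1}P_tw|^2\frac{dt}t\Big)^{1/2}\Big\|_{L^Q}.
\end{equation}

\emph{Step 1: decomposing $w$.} We have $w=8\int_0^\infty P_t^2w\,dt/t$. Put
$$w_j=8\int_{2^{-j-1}}^{2^{-j}}P_t^2w\,\frac{dt}t,\qquad g_j=\Big(\int_{2^{-j-1}}^{2^{-j}}|P_tw|^2\frac{dt}t\Big)^{1/2}.$$
Fix $j_0$ with $2^{-j_0}\le1/L$. Then $\|\sum_{j<j_0}w_j\|_{L^\infty}\lesssim\|w\|_{L^Q}$. Since $|P_tw|\lesssim t^2\|\Delta w\|_{L^\infty}$, we can choose $j_1$ with $\|\sum_{j>j_1}w_j\|_{L^\infty}\le\|w\|$. No constant below depends on $j_1$.

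For $j_0\le j\le j_1$, take a maximal $2^{-j}$-separated set $\{x_I\}$, and put $r_I=2^{-j}$ and $B_I=B(x_I,2r_I)$. Take a partition of unity by $C/r_I$-Lipschitz functions $\varphi_I\ge0$ that vanish outside $B_I$. Let $a_I=\varphi_I\,\pi w_j$, where $\pi$ is the fiberwise projection onto $E$. Then
\begin{equation}\label{eq:rest}
\Big\|w-\sum_Ia_I\Big\|_{L^\infty}\lesssim\|w\|.
\end{equation}
The kernel bounds give $|w_j|+r_I|\nabla_bw_j|\lesssim\inf_{B_I}\cM g_j$ on $B(x_I,8r_I)$. So hypothesis (ii) of Proposition~\ref{prop:basic} holds with $c_I=C\inf_{B_I}\cM g_j$; we discard any $I$ with $c_I=0$. Hypothesis (i) holds by doubling.

Let $F_j=\sum_{r_I=2^{-j}}r_I^{-1}c_I\mathbf 1_{B_I}$. Then $F_j\lesssim2^j\cM g_j$, so \eqref{eq:LP} and the Fefferman-Stein maximal inequality give
\begin{equation}\label{eq:Fj}
\Big\|\Big(\sum_jF_j^2\Big)^{1/2}\Big\|_{L^Q}\lesssim\|w\|.
\end{equation}
Since $Q\ge2$, this implies $\sum_Ic_I^Qr_I^{-Q}|B_I|\lesssim\|w\|^Q$. By \eqref{eq:vol},
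\begin{equation}\label{eq:cI}
\Big(\sum_Ic_I^Q\Big)^{1/Q}\lesssim\|w\|,\qquad c_I\lesssim\Big(1+\frac{\rho(y)}{r_I}\Big)^{-1/Q}\|w\|\quad\text{for }y\in B_I.
\end{equation}

\emph{Step 2: choosing the corrections.} Let $\Omega_I=\{y\in B_I:r_I<L\rho(y)\}$. Let $\cC_I$ be the convex set of all $h\in\cK$ with
\begin{equation}\label{eq:mol}
|X^\alpha h(x)|\le C_1c_I\int_{B_I}\frac{dz}{(r_I+d(x,z))^{|\alpha|}\,V(x,r_I+d(x,z))}\quad\text{for }|\alpha|\le2.
\end{equation}
For $y\in B_I\setminus\Omega_I$, take $\Phi$ as in \eqref{eq:peak} with $r=r_I$ and $e=a_I(y)$. By doubling and \eqref{eq:vol}, $|B_I|\simeq r_I^Q$ and $V(x,r_I+d(x,z))\simeq(r_I+d(x,y))^Q$ for $z\in B_I$. So $\Phi\in\cC_I$ if $C_1$ is large enough. Also, $a_I-\Phi$ vanishes at $y$, is $Cc_I/r_I$-Lipschitz, and equals $-\Phi$ outside $B(y,4r_I)$. Thus hypothesis (iii) holds.

The second bound in \eqref{eq:cI}, summed as a geometric series, gives $\sum_{I:\,y\in\Omega_I}c_I\lesssim\|w\|$ for every $y$. Proposition~\ref{prop:basic} with $p=Q$, together with \eqref{eq:rest}, now provides $h_I\in\cC_I$ such that $h=\sum_Ih_I\in\cK$ satisfies $\|w-h\|_{L^\infty}\lesssim\|w\|$.

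\emph{Step 3: estimating $\|h\|$.} By the kernel bounds, $|t^{-1}P_tv|$ is at most a constant times each of
\begin{equation}\label{eq:three}
t^{-1}\cM v,\qquad\cM(|v|+|\nabla_bv|),\qquad t\,\cM(\Delta v).
\end{equation}
Fix $j$, let $r=2^{-j}$, and put $h_j=\sum_{r_I=r}h_I$. Since $M$ has finite diameter, \eqref{eq:mol} gives $|\Delta h_j|\lesssim r^{-1}\cM F_j$. We use this when $t\le r$.

When $t>r$, choose $1/t$-Lipschitz cutoffs $\zeta_I$ equal to $1$ on $B(x_I,t)$ and to $0$ outside $B(x_I,2t)$. Let $v'=\sum_{r_I=r}\zeta_Ih_I$ and $v''=h_j-v'$. Splitting the integrals in \eqref{eq:mol} into dyadic annuli about $x$, we find
$$|v'|\lesssim r\log(2t/r)\,\cM F_j,\qquad|v''|+|\nabla_bv''|\lesssim(r/t)\,\cM F_j.$$
So in all cases \eqref{eq:three} yields
$$|t^{-1}P_th_j|\lesssim\min\{2^jt,(2^jt)^{-1/2}\}\,\cM\cM F_j.$$
By the Cauchy-Schwarz inequality, $\int_0^\infty|t^{-1}P_th|^2\,dt/t\lesssim\sum_j(\cM\cM F_j)^2$. Then \eqref{eq:LP}, the Fefferman-Stein inequality and \eqref{eq:Fj} give $\|h\|\lesssim\|w\|$.
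\end{proof}

\section{Properties of the projection onto $\ker A^*$}\label{sec:Pi}

Let $A$ be maximally subelliptic, and define
$$K_t=2k\,t^{2k}Ae^{-t^{2k}\cL},\qquad D_t=K_tA^*=AK_t^*,$$
\begin{equation}\label{eq:Pi}
\Pi=\mathrm{Id}-AGA^*=\mathrm{Id}-\int_0^\infty D_t\,\frac{dt}t.
\end{equation}
Then $\Pi$ preserves smoothness, and $A^*\Pi=0$. Since $A$ annihilates $\ker\cL$, Theorem~\ref{thm:street} and the spectral gap give, for all $t>0$,
\begin{equation}\label{eq:Kt}
|X_x^\alpha X_y^\beta K_t(x,y)|\lesssim t^{k-|\alpha|-|\beta|}\,V(x,t)^{-1}e^{-cd(x,y)/t-ct}.
\end{equation}
By \eqref{eq:vol}, it follows that
\begin{equation}\label{eq:Dt}
|X_x^\alpha D_t(x,y)|\lesssim t^{-Q-|\alpha|}e^{-cd(x,y)/t}.
\end{equation}

\begin{prop}\label{prop:bump}
Let $\psi$ be a bump at $(y,r)$, where $\rho(y)\le r\le1$. Then, for all $\alpha$,
\begin{align}
|X^\alpha D_t\psi(x)|&\lesssim\min\{(t/r)^{2k},(r/t)^Q\}\,(r+t)^{-|\alpha|}e^{-cd(x,y)/(r+t)},\label{eq:Dpsi}\\
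|X^\alpha\Pi\psi(x)|&\lesssim r^Q(r+d(x,y))^{-Q-|\alpha|}.\label{eq:Pipsi}
\end{align}
\end{prop}

\begin{proof}
For $t\ge r$, \eqref{eq:Dpsi} follows from \eqref{eq:Dt}, since $\|\psi\|_{L^1}\lesssim r^Q$. For $t<r$, put $s=t^{2k}$, $T=r^{2k}$ and $f=A^*\psi$. Taylor's formula at $T$ reads
$$e^{-s\cL}f=\sum_{j<J}\frac{(T-s)^j}{j!}e^{-T\cL}\cL^jf+\int_s^T\frac{(s'-s)^{J-1}}{(J-1)!}e^{-s'\cL}\cL^Jf\,ds'.$$
For $s'\le T$, \eqref{eq:heat} gives
$$|X^\alpha Ae^{-s'\cL}\cL^jf(x)|\lesssim(s')^{-(k+|\alpha|)/2k}\,r^{-k-2kj}e^{-cd(x,y)/r}.$$
Taking $J>(k+|\alpha|)/2k$, we obtain $|X^\alpha Ae^{-s\cL}f(x)|\lesssim r^{-2k-|\alpha|}e^{-cd(x,y)/r}$. This proves \eqref{eq:Dpsi}. Integrating in $t$ gives \eqref{eq:Pipsi}.
\end{proof}

Fix $y_0\in\Sigma$. Call a smooth function $\Phi$ on $\R^n$ \emph{decaying} if $|\hat X^\alpha\Phi(z)|\le C_\alpha(1+\|z\|)^{-Q-|\alpha|}$ for all $\alpha$. Schwartz functions are decaying. We identify the fibers of $E$ near $y_0$ using the chosen frame.

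\begin{prop}\label{prop:cancel}
For $e\in E_{y_0}$, the following are equivalent.
\begin{enumerate}[(i)]
\item The equation $\hat Au=e\,\delta_0$ has a distribution solution near $0$.
\item $\langle\Phi(0),e\rangle=0$ for every decaying $\Phi$ with $\hat A^*\Phi=0$.
\item Along every critical sequence at $y_0$, $\langle\Pi\phi_i(y_i),e\rangle\to0$ for all $\phi\in C_c^\infty(\R^n;E_{y_0})$.
\item The same holds along some critical sequence at $y_0$.
\end{enumerate}
\end{prop}

\begin{proof}
(i)$\Rightarrow$(ii). Let $\chi$ be a cutoff equal to $1$ near $0$ and supported where the equation holds. Put $\phi^\lambda(z)=\chi(z)\Phi(\lambda\cdot z)$. By homogeneity, $\hat A^*\phi^\lambda$ is supported in a fixed compact set not containing $0$. It is $O(\lambda^{-Q})$ in every $C^N$ as $\lambda\to\infty$. Hence $\langle\Phi(0),e\rangle=(\hat A^*\phi^\lambda,u)\to0$.

(ii)$\Rightarrow$(iii). By \eqref{eq:Pipsi}, the functions $(\Pi\phi_i)\circ\Psi_i$ are bounded in $C^\infty_{\rm loc}$. Every subsequential limit $\Phi$ solves $\hat A^*\Phi=0$, and is decaying by \eqref{eq:Pipsi} and (S1). So $\langle\Phi(0),e\rangle=0$.

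(iii)$\Rightarrow$(iv) is trivial.

(iv)$\Rightarrow$(i). Let $\phi$ be supported in $U=\{\|z\|<1\}$. We claim that for each $\tau>0$,
\begin{equation}\label{eq:claim}
\limsup_{i\to\infty}|D_{\tau r_i}\phi_i(y_i)|\le C\min\{\tau^k,\tau^{-Q}\}\,\|\hat A^*\phi\|_{L^\infty},
\end{equation}
with $C$ independent of $\phi$ and $\tau$. Put $t=\tau r_i$. We have $D_t\phi_i=K_tA^*\phi_i$, and $r_i^k(A^*\phi_i)\circ\Psi_i\to\hat A^*\phi$ uniformly. For $\tau\le1$ the claim is therefore immediate from \eqref{eq:Kt}.

For $\tau>1$, write $\Psi_{y,1}^*(dx)=J(y,z)\,dz$ and
$$\kappa_i(z)=t^{Q-k}K_t\big(y_i,\Psi_{y_i,t}(z)\big)\,J(y_i,t\cdot z).$$
A change of variables gives
$$D_t\phi_i(y_i)=\tau^{k-Q}\int_U\kappa_i(\tau^{-1}\cdot z)\big(\hat A^*\phi(z)+o(1)\big)\,dz.$$
The sequence $(y_i,\tau r_i)$ is also critical. So by \eqref{eq:Kt}, for large $i$ the $\kappa_i$ are bounded in $C^k(\overline U)$ by a constant independent of $\tau$. By Taylor's formula, $\kappa_i(\tau^{-1}\cdot z)=p_i(z)+O(\tau^{-k})$ on $U$, where $p_i$ is a polynomial of weighted degree less than $k$. The operator $\hat A$ lowers weighted degrees by $k$, so it annihilates such polynomials. Thus $\int p_i\,\hat A^*\phi\,dz=0$, and \eqref{eq:claim} follows.

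By \eqref{eq:Pi} and (iv),
$$\langle\phi(0),e\rangle=\lim_{i\to\infty}\int_0^\infty\langle D_{\tau r_i}\phi_i(y_i),e\rangle\frac{d\tau}\tau.$$
The integrands have a common integrable majorant, by \eqref{eq:Dpsi}. So \eqref{eq:claim} gives
\begin{equation}\label{eq:dual}
|\langle\phi(0),e\rangle|\le C\|\hat A^*\phi\|_{L^\infty}\quad\text{for all }\phi\in C_c^\infty(U).
\end{equation}
By the Hahn-Banach theorem, some finite measure $u$ on $U$ solves $\hat Au=e\,\delta_0$.
\end{proof}

\begin{prop}\label{prop:peaks}
If $A$ is canceling at every point of $\Sigma$, then the space of smooth solutions of $A^*\Phi=0$ has peaks.
\end{prop}

\begin{proof}
Otherwise, for each integer $L=i$ the defining property fails at some $(y_i,r_i)$ with $i\rho(y_i)\le r_i\le1/i$. After passing to a subsequence, this is a critical sequence at a point $y_0\in\Sigma$.

The $E_{y_0}$-valued distributions $T_i\phi=\Pi\phi_i(y_i)$ are bounded by \eqref{eq:Pipsi}, so a further subsequence converges to some $T$. A vector orthogonal to the range of $T$ satisfies (iv) of Proposition~\ref{prop:cancel}, and so is zero by cancellation. Thus $T$ is onto.

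Choose finitely many $\phi^l$ such that the $T\phi^l$ form a basis. For large $i$, each $e\in E_{y_i}$ is then a combination of the $\Pi\phi_i^l(y_i)$ with coefficients $O(|e|)$. By \eqref{eq:Pipsi}, the same combination of the $\Pi\phi^l_i$ satisfies \eqref{eq:peak} with a constant independent of $i$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Proposition~\ref{prop:peaks} and Lemma~\ref{lem:approx} show that (a) implies (d). It is clear that (c) implies (b).

\begin{proof}[Proof that (d) implies (c)]
Write $u=u_0+GA^*Au$, where $u_0$ is the projection of $u$ onto $\ker\cL$. This kernel is a finite-dimensional space of smooth sections, so $\|u_0\|_{NL^{k-1,Q'}}\lesssim\|u\|_{L^1}$.

Let $|\alpha|\le k-1$, let $g$ be smooth, and put $w=AG(X^\alpha)^*g$. By Theorem~\ref{thm:street}, $\|w\|_{NL^{1,Q}}\lesssim\|g\|_{L^Q}$. With $b$ as in (d),
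$$|(X^\alpha(u-u_0),g)|=|(Au,w)|=|(Au,b)|\lesssim\|Au\|_{L^1+(NL^{1,Q})^*}\|g\|_{L^Q}.$$
Taking the supremum over $g$ proves (c).
\end{proof}

\begin{proof}[Proof that (b) implies (a)]
Suppose that at some $y\in\Sigma$, a unit vector $e$ satisfies the conditions of Proposition~\ref{prop:cancel}. We use (iii) with $y_i=y$.

Fix $\chi\in C_c^\infty(\R^n)$ with $\chi(0)=1$. For small $s$, let $\psi^s=(\chi\circ\Psi_{y,s}^{-1})\,e$, which is a bump at $(y,s)$. Given an integer $J\geq1$ and a small $r$, put $R=2^Jr$ and
$$w=\sum_{j=1}^J\psi^{2^jr},\qquad u(x)=\int_r^RK_t^*(x,y)e\,\frac{dt}t.$$
Thus $Au(x)=\int_r^RD_t(x,y)e\,dt/t$. Below, constants are independent of $J$ and $r$, and $o(1)$ refers to $r\to0$ with $J$ fixed.

The section $w$ is supported in $B(y,CR)$, and $|w|+|\nabla_bw|\lesssim(r+d(\cdot,y))^{-1}$. Since $V(y,t)\simeq t^Q$, we get $\|w\|_{NL^{1,Q}}\lesssim J^{1/Q}$. By \eqref{eq:Pi}, \eqref{eq:Dpsi} and (iii),
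\begin{align*}
(w,Au)&=\sum_{j=1}^J\int_r^R\langle D_t\psi^{2^jr}(y),e\rangle\frac{dt}t\\
&=\sum_{j=1}^J\Big(1-\langle\Pi\psi^{2^jr}(y),e\rangle+O(2^{-j}+2^{j-J})\Big)=J+O(1)+o(1).
\end{align*}

Next we bound $u$ and $Au$ in $L^1$. By \eqref{eq:Kt}, $\|u\|_{L^1}\lesssim R^k=o(1)$. For $x\ne y$, let $\Theta(x)=\int_0^\infty D_t(x,y)e\,dt/t$, and let $\mathcal R=\{x:r\le d(x,y)\le R\}$. By \eqref{eq:Dt}, both $\int_{M\setminus\mathcal R}|Au|$ and $\int_{\mathcal R}|Au-\Theta|$ are $O(1)$.

We also have $|X^\alpha\Theta|\lesssim d(\cdot,y)^{-Q-|\alpha|}$, so the functions $r^Q\,\Theta\circ\Psi_{y,r}$ are bounded in $C^1_{\rm loc}(\R^n\setminus\{0\})$. If a smooth section $\psi$ vanishes near $y$, then $(\psi,\Theta)=-\langle\Pi\psi(y),e\rangle$. So by (iii) these functions tend to zero weakly on $\R^n\setminus\{0\}$, and hence locally uniformly. By (S1), $\int_{\mathcal R}|\Theta|=o(1)$. Therefore $\|Au\|_{L^1}\le C+o(1)$.

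One integration by parts and (b) now give
$$|(w,Au)|\lesssim\|w\|_{NL^{1,Q}}\|u\|_{NL^{k-1,Q'}}\lesssim J^{1/Q}(1+o(1)).$$
Letting $r\to0$, we find $J\lesssim J^{1/Q}$ for all $J$. This is impossible, since $Q\ge2$.
\end{proof}

\begin{example}\label{ex}
On a flat torus $\mathbb T^2$ with coordinate $z=x_1+ix_2$, take a Hermitian holomorphic line bundle $\Lambda$ of degree one, with its Chern connection. It has a holomorphic section $a$ with a single, simple zero. Let $M=\mathbb T^2\times S^1$, with last coordinate $t$. We use the vector fields $\partial_{x_1}$, $\partial_{x_2}$ and $a_l\partial_t$, where the $a_l$ are the real components of $a$. Then $Q=4$, and $\Sigma$ is the circle $\{a=0\}$.

For a section $f$ of $\Lambda$ and a function $g$, put
$$A(f,g)=(aDg-\nabla_zf,\ \bar aDf-\partial_{\bar z}g),\qquad D=-i\partial_t.$$
Since $a$ is holomorphic, the cross terms in $\|A(f,g)\|_{L^2}^2$ cancel. So $A$ is maximally subelliptic. Off $\Sigma$ it is a square elliptic system, and is not canceling.

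At a point of $\Sigma$, after normalizing the frame and $t$, we have
$$\hat A^*(u,v)=(\partial_{\bar z}u+zDv,\ \partial_zv+\bar zDu).$$
This annihilates $e^{i\tau t-|\tau||z|^2}(1,\operatorname{sgn}\tau)$ for every $\tau\ne0$. Averaging in $\tau$ gives Schwartz solutions with values $(1,1)$ and $(1,-1)$ at the origin. By Proposition~\ref{prop:cancel}, $A$ is canceling on $\Sigma$. Hence $\|(f,g)\|_{L^{4/3}}\lesssim\|A(f,g)\|_{L^1}+\|(f,g)\|_{L^1}$.
\end{example}

\section{Proof of Theorem \ref{thm:CR}}\label{sec:CR}

\begin{proof}[Proof of (a)]
We show that the smooth $\db$-exact $(0,q)$-forms have peaks when $q\ge1$. Let $L$ be large and $L\rho(y)\le r\le1/L$. Then $y$ is close to the compact set $\Sigma$, so (S1) and (S2) provide a scalar bump $\chi$ at $(y,r)$ with $\chi(y)=1$.

Take a function $\ell$ with $\ell(y)=0$ and a $(0,q-1)$-form $\eta$, both uniformly smooth. Since $|\ell|\lesssim r$ on the support of $\chi$, the form $\db(\chi\ell\eta)$ is a bump at $(y,r)$. Its value at $y$ is $\db\ell(y)\wedge\eta(y)$, and these values include an orthonormal basis of the fiber. Now apply Lemma~\ref{lem:approx}.
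\end{proof}

The forms $\db^*(\chi\ell\eta)$ give, in the same way, the analogous statement for $\db^*$ in degrees $q\le\nu-1$. There remain $\db$ in degree $0$ and $\db^*$ in degree $\nu$. From now on we assume the hypotheses of (b).

Let $y_0\in\Sigma$, and let $\overline Z_1,\dots,\overline Z_\nu$ be an orthonormal frame of $T^{0,1}M$ near $y_0$. Let $\overline W_j$ be the limit of $\Psi_{y_0,r}^*(r\overline Z_j)$ as $r\to0$.

\begin{prop}\label{prop:model}
There is a Schwartz function $\Phi$ on $\R^{2\nu+1}$ with $\Phi(0)=1$ and $\overline W_j\Phi=0$ for all $j$.
\end{prop}

\begin{proof}
The weights are $(1,\dots,1,m)$. By homogeneity, in suitable linear coordinates $(z,t)\in\C^\nu\times\R$ we have $\overline W_j=\partial_{\bar z_j}+\beta_j\partial_t$. Here the $\beta_j$ are polynomials in $z,\bar z$, homogeneous of degree $m-1$.

Since $[\overline Z_j,\overline Z_l]$ is a section of $T^{0,1}M$, rescaling gives $[\overline W_j,\overline W_l]=0$. So $\beta_j=\partial_{\bar z_j}F$ for a homogeneous polynomial $F$ of degree $m$. With $P=-\operatorname{Im}F$ we have $[W_j,\overline W_l]=-2iP_{j\bar l}\,\partial_t$.

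Replacing $t$ by $-t$ if necessary, we see that $(P_{j\bar l})$ is a pointwise limit of positive multiples of Levi matrices of $M$. Hence $P$ is plurisubharmonic, and in any unitary coordinates
\begin{equation}\label{eq:comp}
|P_{j\bar l}|\le CP_{1\bar1}\quad\text{on }\C^\nu.
\end{equation}
Also $P_{1\bar1}\not\equiv0$, because the $\hat X_l$ satisfy H\"ormander's condition.

We claim that $P$ is not harmonic on any complex line through $0$. This is clear if $\nu=1$. If $\nu\ge2$ and the claim fails, we may assume that $P_{1\bar1}$ vanishes along the $z_1$-axis to exact order $s\ge1$. By \eqref{eq:comp}, each $P_{j\bar1}$ vanishes there to order at least $s$. So do $\partial_{z_j}P_{1\bar1}=\partial_{z_1}P_{j\bar1}$ and their conjugates. Then $P_{1\bar1}$ vanishes to order at least $s+1$, a contradiction.

We now use a theorem of Noell \cite{No}: if a homogeneous plurisubharmonic polynomial $P$ is not harmonic on any complex line through $0$, then $P-H$ is plurisubharmonic for some function $H$ that is homogeneous of the same degree, and smooth and positive away from $0$. By \cite[Theorem 4.4.4]{Ho}, there is then an entire function $f$ with $f(0)=1$ and
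$$\int_{\C^\nu}|f|^2e^{-2(P-H)}(1+|z|^2)^{-3\nu}<\infty.$$
On the ball of radius $(1+|z|)^{1-m}$ about $z$, both $P$ and $H$ vary by $O(1)$. Cauchy's estimates on these balls show that $fe^{-P}$ is a Schwartz function. Take $\eta\in C_c^\infty(1,2)$ with integral one, and set
$$\Phi(z,t)=\int\eta(\tau)\,f(\tau^{1/m}z)\,e^{i\tau(t-F(z))}\,d\tau.$$
Since $|e^{-i\tau F(z)}|=e^{-P(\tau^{1/m}z)}$, this is a Schwartz function. It is annihilated by the $\overline W_j$, because $z$ and $t-F$ are.
\end{proof}

\begin{proof}[Proof of (b)]
Let $K$ denote the relative inverse of $\db$ in each degree. It gives the minimal $L^2$ solution on the range of $\db$, and vanishes on the orthogonal complement of that range. In both cases we settle the two remaining degrees, and check that $\db$ has closed range and
\begin{equation}\label{eq:K}
K,K^*\colon L^Q\to NL^{1,Q}\quad\text{are bounded}.
\end{equation}

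\emph{The case $\nu\ge2$.} For $1\le q\le\nu-1$, the operator $A=(\db,\db^*)$ on $(0,q)$-forms is maximally subelliptic \cite{K}. The nilpotent approximations of $\db$ and $\db^*$ involve only the $\overline W_j$ and only the $W_j$, respectively. So they annihilate $\Phi$ and $\overline\Phi$, respectively, times any constant form. By Proposition~\ref{prop:cancel}, $A$ is canceling on $\Sigma$, and Theorem~\ref{thm:main}(d) applies.

Now $A^*(w',w'')=\db^*w'+\db w''$, and the two terms are orthogonal. Taking $q=1$ and $q=\nu-1$ therefore settles the two remaining degrees. In every degree, $\db$ starts or ends in a degree between $1$ and $\nu-1$. So it has closed range, and $K$ equals $G\db^*$ or $\db^*G$. Thus \eqref{eq:K} follows from Theorem~\ref{thm:street}.

\emph{The case $\nu=1$.} By \cite{Ch,NRSW,CNS}, $\db$ has closed range, the Szeg\H o projection $S=\mathrm{Id}-K\db$ is a non-isotropic smoothing operator of order $0$, and $K$ is one of order $1$. We use three consequences: \eqref{eq:K} holds, $S$ satisfies \eqref{eq:Pipsi}, and $|K(x,y)|\lesssim d(x,y)/V(x,d(x,y))$.

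Suppose that along some critical sequence, $S\phi_i(y_i)\to0$ for all $\phi$. For $\phi$ supported in $U$, the kernel bound gives $|K\db\phi_i(y_i)|\lesssim r_i\|\db\phi_i\|_{L^\infty}$. In the limit, $|\phi(0)|\le C\|\overline W_1\phi\|_{L^\infty}$. But this fails for $\phi=\chi\,\Phi(\lambda\cdot{})$ and large $\lambda$, where $\chi\in C_c^\infty(U)$ equals $1$ near $0$. So there is no such sequence.

The proof of Proposition~\ref{prop:peaks}, with $S$ in place of $\Pi$, now shows that the smooth CR functions have peaks. Lemma~\ref{lem:approx} settles $\db$ in degree $0$. For $\db^*$ in degree $1$, define a nowhere vanishing $(0,1)$-form $\eta$ by $\langle v,\eta\rangle\,dx=v\wedge dz_1\wedge dz_2$. By Stokes' theorem, $\db^*(\bar h\eta)=0$ for every smooth CR function $h$. These forms have peaks as well.

\emph{Conclusion.} If $f\in L^Q$ is in the range of $\db$, then $f=\db Kf$. By \eqref{eq:K} and what we have proved, $Kf$ can be replaced by a continuous $b$ with the required bound. For $u$ as in \eqref{eq:GN} we have $u=K\db u+K^*\db^*u$. So for smooth $g$,
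$$(u,g)=(\db u,K^*g)+(\db^*u,Kg)=(\db u,b')+(\db^*u,b''),$$
where $b'$ and $b''$ have norm $O(\|g\|_{L^Q})$ in $L^\infty\cap NL^{1,Q}$. This proves \eqref{eq:GN}.
\end{proof}

\section{Proof of Theorem \ref{thm:corona}}\label{sec:corona}

On $\mathbb S$ we have $d(x,y)\simeq|1-\langle x,y\rangle|^{1/2}$ and $V(x,r)\simeq r^Q$ for $r\le1$. Since $p>Q$, the algebra $L^\infty\cap B_p$ contains all Lipschitz functions. Write $\cA=H^\infty(\mathbb B)\cap B_p$. This is a Banach algebra with norm $\|\cdot\|_{L^\infty}+[\,\cdot\,]_p$.

\begin{prop}\label{prop:Besov}
Every $w\in L^\infty\cap B_p$ can be written as $h+b$, with $h\in\cA$ and $b$ continuous on $\mathbb S$.
\end{prop}

\begin{proof}
For $j\ge0$ take $x_I$, $r_I=2^{-j}$, $B_I$ and $\varphi_I$ as in Section~\ref{sec:LP}. Let $w_{B_I}$ be the mean of $w$ on $B_I$. Put $w_j=\sum_{r_I=2^{-j}}w_{B_I}\varphi_I$ and $a_I=\varphi_I(w_{j+1}-w_j)$. Then $w=w_0+\sum_j\sum_{r_I=2^{-j}}a_I$ in $L^p$. Hypothesis (ii) of Proposition~\ref{prop:basic} holds with
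$$c_I^p=Cr_I^{-2Q}\iint_{B(x_I,8r_I)^2}|w(x)-w(y)|^p\,dx\,dy.$$
Summing over $I$ gives $\sum_Ic_I^p\lesssim[w]_p^p$.

Let $\cC_I$ consist of the functions $h$ holomorphic near $\overline{\mathbb B}$ such that
$$|h|+r_I|\nabla_bh|\le C_1c_I\big(1+d(\cdot,x_I)/r_I\big)^{-Q-1}\quad\text{on }\mathbb S.$$
We have $\operatorname{Re}(1-\langle x,y\rangle)\ge0$ and $|\nabla_b\langle\cdot,y\rangle|\lesssim d(\cdot,y)$. So for $y\in B_I$ and $C_1$ large, the function
$$x\mapsto a_I(y)\Big(\frac{r_I^2}{r_I^2+1-\langle x,y\rangle}\Big)^{Q}$$
belongs to $\cC_I$. It verifies hypothesis (iii) with $\Omega_I$ empty.

Group the levels $j$ into consecutive finite blocks, so that the $\ell^p$ norms of $(c_I)$ over the blocks are summable. Applying Proposition~\ref{prop:basic} to each block gives $h_I\in\cC_I$ such that $\sum_I|a_I-h_I|$ converges uniformly. Hence $b=w_0+\sum_I(a_I-h_I)$ is continuous.

Let $h_j=\sum_{r_I=2^{-j}}h_I$ and $\gamma_j^p=\sum_{r_I=2^{-j}}c_I^p$. The definition of $\cC_I$ gives $\|h_j\|_{L^p}\lesssim2^{-jQ/p}\gamma_j$. So $h=w-b=\sum_jh_j$ converges in $L^p$. It is bounded, and therefore lies in $H^\infty$. The same definition gives, for every integer $l$,
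$$\Big(2^{2lQ}\iint_{d(x,y)<2^{-l}}|h_j(x)-h_j(y)|^p\Big)^{1/p}\lesssim2^{(l-j)Q/p}\min\{1,2^{j-l}\}\,\gamma_j.$$
Since $0<Q/p<1$, Young's inequality on $\mathbb Z$ yields $[h]_p\lesssim\|\gamma\|_{\ell^p}<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corona}]
If the $f_j$ generate a proper ideal, then some character $\chi$ of $\cA$ vanishes on all of them. Since $[g^s]_p\le s\|g\|_{L^\infty}^{s-1}[g]_p$ for integers $s\ge1$, the spectral radius formula gives $|\chi(g)|\le\|g\|_{L^\infty}$. So $\zeta=(\chi(z_1),\dots,\chi(z_{\nu+1}))$ lies in $\overline{\mathbb B}$. By polynomial approximation, $\chi(g)=g(\zeta)$ for every $g\in\cA$ that is continuous on $\mathbb S$.

Suppose first that $\zeta\in\mathbb B$, and let $f\in\cA$. By Proposition~\ref{prop:Besov}, on $\mathbb S$ we can write
$$f\,\frac{\overline{z_l-\zeta_l}}{|z-\zeta|^2}=h_l+b_l.$$
Then $f-\sum_l(z_l-\zeta_l)h_l$ belongs to $\cA$, and on $\mathbb S$ it equals the continuous function $\sum_l(z_l-\zeta_l)b_l$. Applying $\chi$ gives $\chi(f)=f(\zeta)$. So all the $f_j$ vanish at $\zeta$, contrary to the hypothesis.

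Suppose next that $\zeta\in\mathbb S$. The functions $\bar f_j/\sum_l|f_l|^2$ belong to $L^\infty\cap B_p$, so we can write them as $h_j+b_j$. Let
$$g=1-\sum_jf_j\,(h_j+b_j(\zeta))\in\cA.$$
Then $\chi(g)=1$. On $\mathbb S$ we have $g=\sum_jf_j\,(b_j-b_j(\zeta))$, which tends to zero at $\zeta$. Therefore the functions $2^{-s}(1+\langle z,\zeta\rangle)^sg$ tend to zero in $L^\infty$ as $s\to\infty$. But $\chi$ takes the value $1$ on each of them. This contradiction completes the proof.
\end{proof}

\end{document}
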